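# Geodesic planes in regular covers of closed hyperbolic 3-manifolds are closed or dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any regular cover of a closed hyperbolic 3-manifold $M_0$, other than the universal cover. We prove that every geodesic plane in $M$ is closed or dense, and that it is dense exactly when its image in $M_0$ is dense. This extends the theorem of Ratner and Shah to a class of geometrically infinite manifolds, with no hypothesis on the deck group.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb C)$ and $H=\mathrm{PSL}_2(\mathbb R)$. Put $n_z(\zeta)=\zeta+z$ and $a_t(\zeta)=e^{-t}\zeta$, and let
$$A=\{a_t:t\in\mathbb R\},\qquad U=\{n_r:r\in\mathbb R\},\qquad N=\{n_z:z\in\mathbb C\}.$$
In the frame bundle $\Gamma\backslash G$ of a hyperbolic 3-manifold, $H$-orbits correspond to geodesic planes and $N$-orbits to horospheres.

**Previous results.** Ratner [Ra2] and Shah [Sh] proved that planes in a closed hyperbolic 3-manifold are closed or dense. McMullen, Mohammadi and Oh [MMO1, MMO2] proved this dichotomy in the interior of the convex core of a convex cocompact acylindrical manifold. They also showed that it fails for some quasi-Fuchsian manifolds. There are extensions by Benoist–Oh [BO] and Lee–Oh [LO], and a measure classification by Miller [Mi]. All these results concern geometrically finite manifolds.

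For geometrically infinite manifolds, the known classifications concern horospheres. Invariant measures on abelian covers are rigid, by Sarig [Sa] and Oh–Pan [OP]. Orbit closures are not: Farre, Landesberg and Minsky [FLM1, FLM2] showed that in $\mathbb Z$-covers of surfaces they can be fractal and depend discontinuously on the metric. In [FLM1, §1.1] they ask about $\mathbb Z$-covers of fibered 3-manifolds and about other deck groups.

The underlying question is how much of Ratner's rigidity survives in geometrically infinite manifolds. We show that for planes it survives completely, in every regular cover.

**Theorem A.** *Let $\Gamma_0<G$ be a cocompact lattice and let $\Gamma\ne\{1\}$ be a normal subgroup. Every proper closed $AU$-invariant subset of $\Gamma\backslash G$ lies over a finite union of compact $H$-orbits in $\Gamma_0\backslash G$.*

**Corollary B.** *Let $M\neq\mathbb H^3$ be a regular cover of a closed oriented hyperbolic 3-manifold $M_0$. A geodesic plane in $M$ either covers a closed totally geodesic surface of $M_0$, in which case it is closed, or is dense in $M$. Any family of planes covering infinitely many closed surfaces has dense union.*

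**Corollary C.** *Let $\pi_1M_0\to Q$ be a surjection with nontrivial kernel. For all but finitely many closed totally geodesic surfaces in $M_0$, the image of the surface group has finite index in $Q$.*

To my knowledge, Corollary B is new even for the doubly degenerate $\mathbb Z$-covers of fibered manifolds. We do not classify orbit closures of $U$ or $N$, and we do not treat cusps.

**Method.** The usual arguments need recurrence to compact sets, whereas in a general cover almost every geodesic escapes. We produce recurrence by steering geodesics inside the given plane.

The critical exponent of $\Gamma$ exceeds $1$. We deduce that, for every frame $x$ and most $v$, the plane through $xn_{iv}$ contains a geodesic segment performing a prescribed deck transformation (§§3–5). The given plane might always be exceptional. We therefore run a Markov chain inside it, which steers when it can and otherwise takes a random step and records the error on a stack (§7).

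The main step is a measure rigidity theorem (§8). Away from compact orbits, a stationary measure whose stack does not shrink must be smooth in the direction $n_{iv}$. For a smooth measure steering usually succeeds, so the stack does shrink. Hence the chain is recurrent. A second use of the rigidity theorem then produces a dense horosphere in the orbit closure.

## 2. Conventions and quoted results

The group $\Gamma$ has limit set $\widehat{\mathbb C}$ and is Zariski dense. Passing to a finite-index subgroup of $\Gamma_0$ and its intersection with $\Gamma$, we assume that $\Gamma_0$ is torsion-free.

Put $X=\Gamma\backslash G$ and $X_0=\Gamma_0\backslash G$. The group $Q=\Gamma_0/\Gamma$ acts on $X$ on the left. Fix a finite symmetric generating set $S\ni1$ of $Q$, with word length $|\cdot|$. A *periodic orbit* is a compact $H$-orbit in $X_0$. There are countably many.

Give $G$ a left-invariant Riemannian metric with $\mathfrak h\perp i\mathfrak h$ and $d(1,n_z)\le|z|$. Note that $n_za_t=a_tn_{e^tz}$. The letters $c,C$ denote positive constants that may change from line to line.

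By local rigidity we may assume $\Gamma_0\subset\mathrm{PSL}_2(K)$, where $K\subset\mathbb C$ is a number field containing $i$ and stable under conjugation. For a place $\sigma$, let $\|\cdot\|_\sigma$ be the maximum norm on vectors and matrices over $K_\sigma$. Let $\Sigma$ be the finite set of places at which $\Gamma_0$ is unbounded. It contains the place $\sigma_0$ given by $K\subset\mathbb C$.

Besides mixing of the frame flow on $X_0$, we use the following results.

**(F1)** The critical exponent satisfies $\delta(\Gamma)>\delta(\Gamma_0)/2=1$ [Ro, J].

**(F2)** Every $AU$-invariant probability measure on $X_0$ is a convex combination of Haar measure and measures on periodic orbits [Mo, Ra1].

**(F3)** If $\Gamma_0$ is arithmetic and $\Gamma_0\cap gHg^{-1}$ is non-elementary, then $\Gamma_0gH$ is periodic [MR, §9.5]. If $\Gamma_0$ is not arithmetic, there are only finitely many periodic orbits [MM, BFMS].

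**(F4)** For $\sigma\in\Sigma$ there are $\lambda_\sigma>0$ and a measurable $\Gamma_0$-equivariant map $\phi_\sigma:\widehat{\mathbb C}\to\mathbb P^1(K_\sigma)$ with the following property. For almost every $g$, if $\gamma_t\in\Gamma_0$ and $\gamma_t^{-1}ga_t$ stays bounded as $t\to\infty$, then
$$t^{-1}\log\|\gamma_t^{-1}w\|_\sigma\to\lambda_\sigma\qquad\text{for all }w\notin\phi_\sigma(g(0)).$$
This is Oseledets' theorem, together with positivity of the top exponent for unbounded Zariski dense representations [Mar, Ch. V]; see also [MM].

**(F5)** If $y\in X$ is tangent to a closed geodesic, then $yN$ is dense in $X$ [MS, Cor. 3.2]; see also [FLM1, §2.2].

## 3. Contracting systems in the cosets of $\Gamma$

Let $D$ be the open unit disc. The next lemma combines ideas of [AMS] and [BJ].

**Lemma 3.1.** *After a conjugation in $\mathrm{PSL}_2(\mathbb Q(i))$, there are $\alpha\in(1,2)$, nonempty compact sets $\mathcal C_\sigma\subset\mathbb P^1(K_\sigma)$ for $\sigma\in\Sigma$, with $\mathcal C_{\sigma_0}=\overline D$, and finite sets $\Phi_s\subset\Gamma_0$ mapping to $s\in S$, with these properties.*

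(a) *Each $\gamma\in\Phi_s$ maps $3\overline D$ into $D$. The discs $\gamma\overline D$, $\gamma\in\Phi_s$, are pairwise disjoint, and so are the discs $\gamma^{-1}(\widehat{\mathbb C}\setminus D)$.*

(b) *Each $\gamma\in\Phi_s$ satisfies $|\gamma'|^\alpha\ge1/\#\Phi_s$ on $\overline D$.*

(c) *Each $\gamma\in\Phi_s$ maps $\mathcal C_\sigma$ into itself, and $\|\gamma w\|_\sigma\ge2\|w\|_\sigma$ for $[w]\in\mathcal C_\sigma$.*

*Proof.* There is a finite set $F_0\subset\Gamma$ such that, for any $2\times2$ matrices $m_\sigma,m'_\sigma$ over $K_\sigma$, some $f\in F_0$ satisfies
$$\|m_\sigma fm'_\sigma\|_\sigma\ge c\|m_\sigma\|_\sigma\|m'_\sigma\|_\sigma\qquad\text{for all }\sigma\in\Sigma.\tag{3.1}$$
Indeed, for nonzero matrices, each equation $m_\sigma fm'_\sigma=0$ defines a subset of $\Gamma$ that is not Zariski dense in $\mathrm{PSL}_2$. Finitely many such sets cannot cover $\Gamma$, and compactness gives (3.1).

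Applying (3.1) to pairs $(\gamma,\gamma^{-1})$ with $\gamma\in\Gamma_0$ shows that $\Gamma$ is unbounded at each $\sigma\in\Sigma$. Applying it repeatedly gives $\theta_n\in\Gamma$ with $\|\theta_n\|_\sigma\to\infty$ for all $\sigma\in\Sigma$. Along a subsequence, $\theta_n$ converges projectively to a rank-one matrix $E_\sigma$ at each $\sigma$. Replacing $\theta_n$ by $\theta_nf$, we arrange $E_\sigma^2\ne0$.

Conjugate so that the image of $E_{\sigma_0}$ lies in $D$ and its kernel lies outside $3\overline D$. For $\sigma\ne\sigma_0$, let $\mathcal C_\sigma$ be a compact neighbourhood of the image of $E_\sigma$ that avoids its kernel.

Given $\gamma\in\Gamma_0$, choose $f,f'\in F_0$ with $\|E_\sigma f\gamma f'E_\sigma\|_\sigma\ge c\|\gamma\|_\sigma$ for all $\sigma$. Put $\tilde\gamma=\theta_nf\gamma f'\theta_n$. For a fixed large $n$, every $\tilde\gamma$ has large norm and is projectively close to $E_\sigma$ at every $\sigma$. Hence it satisfies (c) and maps $3\overline D$ into $D$. It has the same image in $Q$ as $\gamma$.

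Take $1<\alpha<\alpha'<\delta(\Gamma)$. For arbitrarily large $t$, the coset $s$ contains at least $e^{\alpha't}$ elements with $\|\gamma\|_{\sigma_0}^2\asymp e^t$. The map $\gamma\mapsto\tilde\gamma$ is boundedly many-to-one, and $|\tilde\gamma'|\asymp e^{-t}$ on $\overline D$.

If $\tilde\gamma_1\overline D$ meets $\tilde\gamma_2\overline D$, then $\tilde\gamma_1^{-1}\tilde\gamma_2$ lies in a compact set independent of $t$. Likewise $\tilde\gamma_1\tilde\gamma_2^{-1}$ is bounded if the inverse discs meet. By discreteness, a subfamily of size at least $ce^{\alpha't}$ satisfies (a). For large $t$ it satisfies (b). ∎

Call the elements of the sets $\Phi_s$ *letters*. By the Schwarz lemma, letters contract $\overline D$ by a factor $3/8$. Their inverses contract $\widehat{\mathbb C}\setminus3D$ by the same factor in the coordinate $1/z$.

For $\mathbf s\in S^{\mathbb N}$, choose $\gamma_i\in\Phi_{s_i}$ independently and uniformly, and put $w_n=\gamma_1\cdots\gamma_n$. Let $\mu_{\mathbf s}$ be the law of $\lim w_n(0)$, and let $\Lambda_{\mathbf s}$ be its support. Both depend continuously on $\mathbf s$. By (a) and (b),
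$$\mu_{\mathbf s}(B(z,\rho))\le C\rho^\alpha.\tag{3.2}$$

## 4. Every projection is absolutely continuous

Let $\mathcal H\subset G$ be the open set of maps with no pole in $3\overline D$. Write $h\in\mathcal H$ as
$$h(z)=h(0)+\frac{e^{\lambda(h)}z}{1+\kappa(h)z},\qquad \lambda(h)\in\mathbb C/2\pi i\mathbb Z,\quad|\kappa(h)|<\tfrac13.$$

**Proposition 4.1.** *For $h\in\mathcal H$, the measure $(\operatorname{Im}h)_*\mu_{\mathbf s}$ has a density $f_{h,\mathbf s}$. The map $(h,\mathbf s)\mapsto f_{h,\mathbf s}$ is continuous into $L^1(\mathbb R)$.*

Algom, Rodriguez Hertz and Wang [ARW] proved absolute continuity of projections of nonlinear self-conformal measures using $L^1$ Littlewood–Paley estimates; see also [JS]. We need varying alphabets and continuity, so we give a proof. It starts with an elementary form of Dolgopyat's cancellation [D].

**Lemma 4.2.** *Fix $k$ and put $\ell=\lceil\log^2n\rceil$. For large $n$, uniformly in $h$, $\mathbf s$ and $\zeta\in\mathbb R+i\mathbb Z$ with $1\le|\zeta|\le n^k$,*
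$$\Big|\mathbb E\big[e^{i\operatorname{Re}(\bar\zeta\lambda(hw_n))}\,\big|\,\text{the last }\ell\text{ letters}\big]\Big|\le n^{-k}.$$

*Proof.* Let $\eta>0$ be a small constant and $m$ a large one, chosen below. Cut $w_n$ into $\lfloor n/2\ell\rfloor$ blocks of length $2\ell$ and a remainder. Each block begins with $aWb$, where:

- $a$ is one letter;
- $W$ is the shortest following word with $|\zeta||W'(0)|\le\eta$;
- $b$ consists of the next $m$ letters.

For large $n$, the word $aWb$ lies in the first half of its block. Condition on everything except the pairs $(a,b)$. These pairs remain independent and uniform.

Write $w_n=w^-aWb\,w^+$. By the chain rule, the change in $\lambda(hw_n)$ caused by changing $(a,b)$ is a uniformly Lipschitz function of $\kappa(hw^-)$ and $w^+(0)$. The other pairs affect these two numbers by $O((3/8)^\ell)$. Therefore
$$\lambda(hw_n)=\text{const}+\sum_i\Psi_i(a_i,b_i)+O\big(n(3/8)^\ell\big),$$
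where $\Psi_i$ is $\lambda(hw_n)$ with all other pairs frozen. It suffices to prove $|\mathbb E\,e^{i\operatorname{Re}(\bar\zeta\Psi_i)}|\le1-c$ for each $i$.

Fix letters $a\ne a^*$, and put $\kappa=\kappa(hw^-a)$ and $\kappa^*=\kappa(hw^-a^*)$. Lemma 3.1(a) gives $|\kappa-\kappa^*|\ge c$. Up to a constant independent of $b$,
$$\operatorname{Re}\bar\zeta\big(\Psi_i(a,b)-\Psi_i(a^*,b)\big)=\varphi(bw^+(0)),\qquad \varphi(z)=2\operatorname{Re}\Big(\bar\zeta\log\frac{1+\kappa^*W(z)}{1+\kappa W(z)}\Big).$$
The function $\varphi$ is harmonic on $2D$, with $c\eta\le|\nabla\varphi|\le C\eta$. Fix $\eta$ so that its oscillation is at most $1$.

Harmonic functions with these gradient bounds form a compact family modulo constants. None is constant on any $\Lambda_{\mathbf s'}$, because its level sets are smooth curves and $\dim\Lambda_{\mathbf s'}>1$. By compactness, the oscillation of $\varphi$ on every $\Lambda_{\mathbf s'}$ is bounded below.

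So if $m$ is large, there are $b,b^*$ with $c\le|\varphi(bw^+(0))-\varphi(b^*w^+(0))|\le1$. The four phases indexed by $\{a,a^*\}\times\{b,b^*\}$ then cannot all be close modulo $2\pi$. Each has probability bounded below, which gives the claim. ∎

*Proof of Proposition 4.1.* Let $k_\rho(x)=\rho^{-1}k_1(x/\rho)$, where $k_1$ is a smooth compactly supported probability density. Put
$$\mathcal D_\rho(m)=\|m*k_\rho-m*k_{\rho/2}\|_1,\qquad \tau=(\alpha-1)/4.$$
If $\mu$ is a probability measure on $2D$ satisfying (3.2), then Cauchy–Schwarz and Plancherel give the usual Marstrand estimate (see [Mat]):
$$\int_0^{2\pi}\mathcal D_\rho\big(\operatorname{Im}(e^{i\theta}\cdot)_*\mu\big)^2d\theta\le C\rho^{2\tau}\int|\hat\mu(\xi)|^2|\xi|^{2\tau-1}d\xi\le C\rho^{2\tau}.\tag{4.1}$$
The last integral is a multiple of the $(1+2\tau)$-energy of $\mu$.

Let $|h'(0)|$ range over a compact subset of $(0,\infty)$. Put $\rho=2^{-j}$ and $\varrho=j^{-3/\tau}$. Stop the random word at the first $n$ with $|(hw_n)'(0)|\le\rho/\varrho$. Then $cj\le n\le Cj$ and $|(hw_n)'(0)|\asymp\rho/\varrho$. By convexity,
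$$\mathcal D_\rho\big((\operatorname{Im}h)_*\mu_{\mathbf s}\big)\le\sum_{cj\le n\le Cj}\mathbb E\,F_n\big(\lambda(hw_n),\kappa(hw_n)\big),$$
where, for a fixed nonnegative Lipschitz cutoff $\chi$ of compact support,
$$F_n(\lambda,\kappa)=\chi\Big(\operatorname{Re}\lambda-\log\frac\rho\varrho\Big)\,\mathcal D_\rho\Big(\Big(\operatorname{Im}\frac{e^\lambda z}{1+\kappa z}\Big)_*\mu_{(s_{n+1},s_{n+2},\dots)}\Big).$$
The function $F_n$ is bounded and $O(1/\varrho)$-Lipschitz. By (4.1), its average over $\operatorname{Im}\lambda$ is $O(j^{-3})$.

We make two approximations, each with error $O(j^{-3})$. First, replace $\kappa(hw_n)$ by a function of the last $\ell$ letters. Second, convolve $F_n$ in $\lambda$ with a positive kernel whose Fourier transform is supported in $|\zeta|\le j^3/\varrho$.

The frequencies with $\operatorname{Im}\zeta=0$ give the average over $\operatorname{Im}\lambda$. The others contribute $O(j^{-3})$, by Lemma 4.2 with $k$ large. Hence
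$$\mathcal D_{2^{-j}}\big((\operatorname{Im}h)_*\mu_{\mathbf s}\big)=O(j^{-2}).$$
The smoothed densities therefore converge in $L^1$, locally uniformly in $(h,\mathbf s)$. Each of them depends continuously on $(h,\mathbf s)$. ∎

## 5. Steering

Fix unit vectors $e_\sigma$ with $[e_\sigma]\in\mathcal C_\sigma$.

**Proposition 5.1.** *There are $c_1>0$ and a compact set $B\subset G$ with the following property. Given $L\in\mathbb N$, $\varepsilon,b\in(0,1)$ and a compact set $B'\subset G$, there is $c_0>0$ such that the following holds for all large $T$.*

*Let $g\in B'$, and let $a\in Q$ satisfy $|a|\le c_1T$. For all $v\in[0,b]$ outside a set of measure at most $\varepsilon b$, there are $r_1,\dots,r_L\in[-1,1]$ and $\gamma_1,\dots,\gamma_L\in\Gamma_0$, all with image $a$ in $Q$, such that:*

1. *$\gamma_k^{-1}g\,n_{r_k+iv}\,a_T\in B$ for each $k$;*
2. *the numbers $r_k$ are $c_0$-separated;*
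3. *for each $\sigma\in\Sigma$, the lines $[\gamma_ke_\sigma]$ are $c_0$-separated and $\|\gamma_ke_\sigma\|_\sigma\ge e^{c_1T}$.*

*The set of these $v$ can be taken to be a disjoint union of intervals with lengths in $[e^{-T}/2,e^{-T}]$, on each of which the data $(r_k,\gamma_k)$ are constant.*

*Proof.* Call $\mathbf p\in\Gamma_0^L$ *spread* if, for each $\sigma\in\Sigma$, the sets $p_k\mathcal C_\sigma$ are pairwise disjoint. Left translates of spread tuples are spread.

Call $(g,\mathbf p)$ *admissible* if each $g^{-1}p_k$ lies in $\mathcal H$ and maps $\overline D$ into the strip $|\operatorname{Re}z|<1$. In that case put
$$\Omega(g,\mathbf p)=\{v:f_{g^{-1}p_k,\mathbf 1}(v)>0\text{ for all }k\},\qquad\mathbf 1=(1,1,\dots).$$
We will use the fact that if $f_n\to f$ in $L^1$, then the measure of $\{f>0\}\setminus\{f_n>0\}$ tends to $0$ on bounded sets.

*Step 1: one spread tuple.* Split $\mu_{\mathbf 1}=\sum_w\mu^w$ according to the first $n$ letters. Let $f^w(\theta,v)$ be the density of $\operatorname{Im}(e^{i\theta}\cdot)_*\mu^w$. The sum $f=\sum f^w$ does not depend on $n$. Write $w\sim w'$ if $w\mathcal C_\sigma$ meets $w'\mathcal C_\sigma$ for some $\sigma$.

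By Lemma 3.1(c), the sets $w_n\mathcal C_\sigma$ shrink to a random point. Its law is stationary for $\Phi_1$. This law has no atoms, since the atoms of maximal mass would form a finite set invariant under the non-elementary group $\langle\Phi_1\rangle$. Plancherel's theorem and dominated convergence now give
$$\sum_{w\sim w'}\iint f^wf^{w'}\,dv\,d\theta=C\sum_{w\sim w'}\iint\frac{d\mu^w(z)\,d\mu^{w'}(z')}{|z-z'|}\longrightarrow0 .$$

So for large $n$, we have $\sum_{w\sim w'}f^wf^{w'}<f^2/L^2$ on a set of $(\theta,v)$ of positive measure. At such a point, $L$ independent words drawn with probabilities $f^w/f$ form a spread tuple with positive probability. Hence there are a spread tuple $\mathbf p$ and a rotation $g_0$ with $|\Omega(g_0,\mathbf p)|>0$.

By Proposition 4.1, on a neighbourhood $\mathcal O$ of $g_0$ the pair $(g',\mathbf p)$ is admissible, $g'^{-1}p_k\overline D\subset D$, and $|\Omega(g',\mathbf p)|\ge c$.

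*Step 2: covering.* By mixing and compactness of $X_0$, there is $t_0>0$ such that every $g\in G$ satisfies $gn_za_{t_0}\in\Gamma_0\mathcal O$ for some $|z|\le1$. Apply this to $gn_{iv}a_t$ with $t\ge1$. We obtain $gn_{iv}a_tn_za_{t_0}=\gamma g'$ with $g'\in\mathcal O$, so
$$g^{-1}\gamma p_k=(n_{iv}a_tn_za_{t_0})\,g'^{-1}p_k .$$
Thus $(g,\gamma\mathbf p)$ is admissible, and $\Omega(g,\gamma\mathbf p)$ fills a fixed proportion of $[v-2e^{-t},v+2e^{-t}]$.

By the Lebesgue density theorem, the sets $\Omega(g,\gamma\mathbf p)$ cover almost all of $\mathbb R$. Finitely many of them cover $[0,b]$ up to measure $\varepsilon b/2$. By Proposition 4.1, they still cover it up to measure $\varepsilon b$ if we perturb $g$ and replace each occurrence of $\mathbf 1$ by any sequence beginning with sufficiently many ones. By compactness of $B'$, finitely many $\gamma$ and one number $n_0$ of initial ones suffice for all $g\in B'$.

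*Step 3: the prescribed image.* For the entry $\gamma p_k$, use the sequence $\mathbf s$ consisting of $n_0$ ones, then a shortest word for $(\gamma p_k)^{-1}a$ in $Q$, then ones. For almost every covered $v$, there are a common $\gamma$ and points
$$r_k+iv\in g^{-1}\gamma p_k\Lambda_{\mathbf s}\qquad(k=1,\dots,L).$$
Take the infinite word coding the $k$-th point. Put $\gamma_k=\gamma p_kw_n$, with $n$ maximal subject to $|(g^{-1}\gamma_k)'(0)|\ge e^{-T}$.

The map $g^{-1}\gamma_k\in\mathcal H$ has derivative comparable to $e^{-T}$ on $\overline D$, and its image of $\overline D$ contains $r_k+iv$. This gives (1), with $B$ depending only on the sets $\Phi_s$.

We have $n\ge cT-O(1)$, where $c$ also depends only on the $\Phi_s$. Put $c_1=c/2$. For large $T$, the element $\gamma_k$ then has image $a$, and $\|\gamma_ke_\sigma\|_\sigma\ge e^{c_1T}$. The separation statements hold because only finitely many spread tuples are used.

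Finally, partition $[0,b]$ into intervals of the stated lengths. On each interval that contains a suitable $v$, use the data of one such $v$. This only replaces $B$ by $B\{n_{iv}:|v|\le1\}$. ∎

Enlarge $B$ so that $\Gamma_0B=G$. Let $B^+$ be its closed unit neighbourhood, and let $\mathcal K$ be the image of $B^+$ in $X$.

## 6. Two estimates for expanding arcs

For a finite union $Y$ of periodic orbits, put $u_Y(x)=\max\{0,-\log d(x,Y)\}$, with $u_\emptyset=0$. We also regard $u_Y$ as a function on $X$ and on $G$. It changes by a bounded amount under bounded elements of $H$.

A point near $Y$ has the form $y\exp w$, with $y\in Y$ and $w\in i\mathfrak h$. View $w$ as a vector field $iq(\zeta)\partial_\zeta$, where $q$ is a real polynomial of degree at most $2$. Moving by $n_ra_t$ replaces $q$ by $e^tq(r+e^{-t}\zeta)$. So if $u_Y(x)$ is finite and large in terms of $Y$ and $t\ge0$, there is such a polynomial $q$ of norm one with
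$$u_Y(xn_ra_t)\le u_Y(x)+\min\{t,\,-t-\log|q(r)|\}+C\qquad(|r|\le2).\tag{6.1}$$
The constant $C$ is independent of $Y$ and $t$.

**Lemma 6.1.** *For $t\ge0$,*
$$\tfrac12\int_{-1}^1u_Y(xn_ra_t)\,dr\le\max\{u_Y(x)-t/2,\,0\}+C_Y .$$

*Proof.* This is the Margulis function argument of [EMM]. Put $f=e^{u_Y/3}$ and $M_tf(x)=\frac12\int_{-1}^1f(xn_ra_t)\,dr$. Since $\int_{-1}^1|q|^{-1/3}\le C$, (6.1) gives $M_tf\le Ce^{-t/3}f+C_{Y,t}$.

If $e^t$ is an integer, cut $[-1,1]$ into $e^t$ equal intervals. This gives $M_{t+t_1}f\le Ce^{-t_1/3}M_tf+C_{Y,t_1}$. Fix $t_1$ large with $e^{t_1}\in\mathbb N$ and iterate, obtaining $M_tf\le Ce^{-t/6}f+C_Y$. Jensen's inequality finishes the proof. ∎

If $\Gamma_0$ is not arithmetic, let $Y_0$ be the union of all periodic orbits, which is finite by (F3). If $\Gamma_0$ is arithmetic, let $Y_0=\emptyset$. Put $u=u_{Y_0}$. The expansion in the next lemma is related to an argument in [MM].

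**Lemma 6.2.** *Suppose that $\Gamma_0$ is not arithmetic.*

(a) *For $x\in X_0\setminus Y_0$, the set $\{xn_ra_t:|r|<1,\ t>0\}$ is dense in $X_0$.*

(b) *There is $c_2>0$ such that the following holds for all large $T$. Let $\sigma\in\Sigma$, let $\|w\|_\sigma=1$, and let $g\in B^+$ satisfy $u(g)\le c_2T$. If $\gamma_r\in\Gamma_0$ is chosen measurably with $\gamma_rgn_ra_T\in B^+$, then*
$$\tfrac12\int_{-1}^1\log\|\gamma_rw\|_\sigma\,dr\ge c_2T .$$

*Proof.* Consider the average of $\delta_{xn_ra_t}$ over $|r|\le1$ and $0\le t\le T$. Any limit of such averages as $T\to\infty$ is $AU$-invariant, even if $x$ varies. If $u(x)\le c_2T$, Lemma 6.1 shows that the limit gives mass at most $2c_2$ to $Y_0$. For fixed $x\notin Y_0$ this mass is zero, so (F2) proves (a).

For (b), take a sequence of counterexamples with $T\to\infty$. Form the same averages in the compact bundle $\Gamma_0\backslash(G\times\mathbb P^1(K_\sigma))$, starting from $(g,[w])$, and let $m$ be a limit.

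Choose a continuous family of norms on the fibres. Let $\psi$ be the logarithmic expansion of a line under $a_1$. This is a continuous function on the bundle. The left side of (b), divided by $T$, tends to $\int\psi\,dm$.

The part $m_1$ of $m$ over $X_0\setminus Y_0$ is $AU$-invariant. It has mass at least $1-2c_2$ and projects to a multiple of Haar measure. We claim that $[w]\ne\phi_\sigma(g(0))$ for $m_1$-almost every $(g,[w])$.

Otherwise $U$-invariance gives $\phi_\sigma(g(r))=\phi_\sigma(g(r'))$ for a set of $(g,r,r')$ of positive measure. Then $\phi_\sigma(\xi)=\phi_\sigma(\xi')$ for a set of pairs of positive Lebesgue measure. Since $\Gamma_0$ is ergodic on pairs, $\phi_\sigma$ is essentially constant. This contradicts Zariski density.

By (F4) and Birkhoff's theorem,
$$\int\psi\,dm\ge(1-2c_2)\lambda_\sigma-2c_2\|\psi\|_\infty .$$
For small $c_2$ this exceeds $c_2$, a contradiction. ∎

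## 7. A Markov chain with a stack

### Constants

We choose constants in the following order. None of them depends on $T$.

* Choose $L_0$ and $C_1$ so that the following holds for large $T$. If $\gamma\in\Gamma_0$ and $\gamma B^+n_ra_T$ meets $B^+$ for some $|r|\le2$, then $\|\gamma\|_\sigma\le e^{C_1T}$ for $\sigma\in\Sigma$, and the image of $\gamma$ in $Q$ is a product of $L_0$ elements of length at most $c_1T$.
* Put $\varepsilon=1/(5L_0+5)$. Choose $L\ge10$ with $(L-1)c_1-C_1>Lc_1/2$.
* Choose $u_0$ so that $|\{v\in[0,1]:u(yn_{iv})>u_0\}|\le\varepsilon/(2L)$ for every $y$. This is possible because $Y_0$ is a compact submanifold nowhere tangent to the flow $n_{iv}$.
* Choose a small $\beta$ with $1/\beta\in\mathbb N$. Changing $g$ and $r\in[-2,2]$ by at most $\beta e^{-T}$ moves $gn_ra_T$ by $O(\beta)$. We require such changes to keep $B$ inside $B^+$, and $\{u\le u_0\}$ inside $\{u\le u_0+1\}$.
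* Choose $C_0\ge1$ so that for every large $T$ there is a locally finite partition of unity $(\psi_j)$ on $X$, with supports of diameter at most $\beta e^{-T}$, satisfying
$$\sum_j|\psi_j(x)-\psi_j(x')|\le C_0e^Td(x,x').$$
* Put $b=\varepsilon/(2C_0)$. Take $c_0\le1/10$ from Proposition 5.1, with $B'=B^+$.

Finally, fix $T$ large in terms of all these constants, with $e^T\in\mathbb N$.

### Definition of the chain

Let $\mathcal A=\{a\in Q:|a|\le c_1T\}\sqcup\{*\}$, where $*$ is an extra copy of the identity.

Call $(x,a)\in X\times\mathcal A$ *good* if $x$ has a lift $g\in B^+\{n_{iv}:0\le v\le1\}$ with data $(r_k,\gamma_k)$ as in Proposition 5.1 for $v=0$, such that also $u(xn_{r_k}a_T)\le u_0$ for all $k$. By that proposition, including its last sentence, and by the choice of $u_0$,
$$|\{v\in[0,b]:(xn_{iv},a)\text{ is not good}\}|\le2\varepsilon b\qquad(x\in\mathcal K,\ a\in\mathcal A).\tag{7.1}$$
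Call $(j,a)$ good if $(x,a)$ is good for some $x\in\operatorname{supp}\psi_j$. For each good $(j,a)$, fix one such point and its data.

The state space is the compact set $Z=\mathcal K\times\mathcal A^{\mathbb N}$. We call the second coordinate the *stack*. From $z=(x,\omega)$, choose $j$ with probability $\psi_j(x)$. If $(j,\omega_1)$ is good, pop with probability $1-\varepsilon$. In all other cases push. The two moves are as follows.

* **Pop.** Choose $k\le L$ uniformly, then choose $r$ uniformly within $\beta e^{-T}$ of $r_k$. Go to $(\omega_1^{-1}xn_ra_T,\ \omega_2\omega_3\cdots)$.
* **Push.** Choose $r\in[-1,1]$ uniformly. Go to $(qxn_ra_T,\ b_1\cdots b_{L_0}\omega)$, where $q=b_1\cdots b_{L_0}$ and $b_i\in\mathcal A\setminus\{*\}$. The letters $b_i$ are chosen so that the new point lies in $\mathcal K$. They depend only on $j$ and on the interval containing $r$, in a fixed subdivision of $[-1,1]$ into intervals of length $\beta e^{-T}$.

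The choices of $\beta$ and $L_0$ make both moves well defined. The transition operator $P$ is Feller and has the following properties.

**(P1)** The joint law of $r$ and the stack operation depends on $\omega$ only through $\omega_1$. It is $C_0e^T$-Lipschitz in $x$ for total variation. Its densities in $r$ have variation bounded in terms of $T$.

**(P2)** The probability that $r$ lies in a given interval of length $c_0/2$ is at most $1/10$.

**(P3)** The law of $r$ dominates $\varepsilon$ times the uniform law on $[-1,1]$.

From now on, $z_n=(x_n,\omega^{(n)})$ denotes a trajectory and $r_0,r_1,\dots$ denote its successive choices of $r$. Put $R_n=\sum_{k<n}r_ke^{-kT}$. Fix a Borel lift $g:\mathcal K\to B^+$. Then
$$g(x_n)=\gamma^{(n)}g(x_0)\,n_{R_n}a_{nT},\tag{7.2}$$
where $\gamma^{(n)}\in\Gamma_0$ is a product of $n$ elements of a fixed finite set.

### Smoothness makes the stack shrink

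The *increment* of a step is $-1$ for a pop and $L_0$ for a push. Let $\mathfrak d(m)$ be the mean increment when the initial law is $m$. It is weak-$*$ continuous in $m$.

Let $\|\cdot\|$ denote total variation distance between probability measures on $X\times\mathcal A^{\mathbb N}$, normalized to be at most $1$. Put
$$\operatorname{Lip}(m)=\sup_{v\ne0}\|mn_{iv}-m\|/|v| .$$
If $z$ and $zn_{ive^{-T}}$ make the same choices, their successors differ exactly by $n_{iv}$. So (P1) gives
$$\operatorname{Lip}(mP)\le e^{-T}\operatorname{Lip}(m)+C_0.\tag{7.3}$$

**Lemma 7.1.** *If $\operatorname{Lip}(m)\le2C_0$, then $\mathfrak d(m)<0$.*

*Proof.* Average the translates $mn_{iv}$ over $v\in[0,b]$. By (7.1), the $m$-probability that $(x,\omega_1)$ is not good is at most $2\varepsilon+2C_0b=3\varepsilon$. So a pop has probability at least $1-4\varepsilon$. Hence $\mathfrak d(m)\le-1+4\varepsilon(L_0+1)<0$. ∎

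### Special planes do not trap the chain

A *limit measure from $z$* is a weak-$*$ limit point of $\frac1n\sum_{k<n}\delta_zP^k$. Every limit measure is stationary.

**Lemma 7.2.** *For each periodic orbit $Y$ there are $\theta,C>0$ such that every limit measure $\nu$ from a state not over $Y$ satisfies $\int e^{\theta u_Y}d\nu\le C$.*

*Proof.* A polynomial of degree at most $2$ and norm one satisfies $|q|\ge c$ on $[-3,3]$ outside two intervals of length $c_0/4$. Here $c$ is independent of $T$.

By (6.1) and (P2), the mean increment of $u_Y$ is at most $-0.6\,T+C\le-1$ wherever $u_Y$ is large. The increments are bounded. So for small $\theta$ we have $Pe^{\theta u_Y}\le(1-\theta/2)e^{\theta u_Y}+C$. Iterate this inequality. ∎

The group $G$ acts on the space $\mathbb R^4$ of Hermitian matrices by $g\cdot\mathbf v=g\mathbf vg^*$. The stabilizer of $\mathbf v_0=\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$ is $H$. Put $\mathbf v(z)=g(x)\cdot\mathbf v_0$. By (7.2), $\mathbf v(z_n)=\gamma^{(n)}\cdot\mathbf v(z_0)$.

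Call the orbit $\Gamma_0gH$ *special* if $g\cdot\mathbf v_0$ is proportional to a matrix over $K$ and has non-elementary stabilizer in $\Gamma_0$. There are countably many special orbits.

**Lemma 7.3.** *A stationary measure gives no mass to the states over a special orbit that is not periodic.*

*Proof.* By (F3), we may assume that $\Gamma_0$ is not arithmetic. The states over the given orbit form an absorbing set $Z'$, on which $\mathbf v$ takes countably many values. Rescale these values so that their entries lie in $K$.

If $Z'$ had positive mass, Poincaré recurrence would give a state in $Z'$ from which, almost surely, $\mathbf v(z_n)=\mathbf v(z_0)$ infinitely often. We show instead that from every state of $Z'$, with positive probability, $\|\mathbf v(z_n)\|_\sigma\to\infty$ for some place $\sigma$.

Let $\sigma\in\Sigma$ and $\|w\|_\sigma=1$. In a pop, $\gamma^{(1)}$ equals $\gamma_k^{-1}$ up to bounded factors, and the factor on the right does not depend on $k$. By Proposition 5.1(3),
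$$\|\gamma_k^{-1}w\|_\sigma\ge c\,|\det(w,\gamma_ke_\sigma)|_\sigma\ge c\,e^{c_1T}$$
for all but at most one $k$. For that $k$, the norm is at least $ce^{-C_1T}$. By the choice of $L$, the mean logarithmic expansion in a pop is at least $c_1T/2$.

Use Lemma 6.2(b) for pushes. Altogether we obtain
$$\mathbb E_z\log\|\gamma^{(1)}w\|_\sigma\ge c_3T-C_3\min\{u(x),T\},\tag{7.4}$$
with $c_3,C_3>0$ independent of $T$. Pops end in $\{u\le u_0+1\}$, so Lemma 6.1 also gives
$$\mathbb E_z\,u(x_1)-u(x)\le-\tfrac12\min\{u(x),T\}+C,\tag{7.5}$$
with $C$ independent of $T$.

Let $\bar\sigma$ be the place obtained from $\sigma$ by complex conjugation, and let $\sigma\in\Sigma\cup\bar\Sigma$. The determinant of $\mathbf v$ is constant. So when $\|\mathbf v\|_\sigma$ is large, $\mathbf v$ is projectively close to a rank-one matrix $ww'^{\,t}$, on which $\gamma$ acts by $(\gamma w)(\bar\gamma w')^t$. Only finitely many elements occur as $\gamma^{(1)}$.

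Apply (7.4) at $\sigma$ and at $\bar\sigma$. If one of these places is not in $\Sigma$, it contributes $O(1)$ instead. Together with (7.5), this shows that
$$W_\sigma=\log\|\mathbf v\|_\sigma-4C_3u$$
has mean increment at least $c_3T-C\ge1$ wherever $W_\sigma$ is large. Its increments are bounded. By Azuma's inequality, once $W_\sigma$ is large enough, it tends to infinity with positive probability.

It remains to reach large values of some $W_\sigma$. By (P3) and Lemma 6.2(a), from any state of $Z'$ the chain reaches infinitely many values of $\mathbf v$, each with positive probability, at states where $u$ is uniformly bounded. Here we round $t$ to a multiple of $T$. This changes $u$ boundedly and changes $\mathbf v$ by one of finitely many elements of $\Gamma_0$.

These values of $\mathbf v$ are bounded at each place outside $\Sigma\cup\bar\Sigma$, and they are integral outside a fixed finite set of places. Since $K$ is discrete in its adeles, they are unbounded at some $\sigma\in\Sigma\cup\bar\Sigma$. ∎

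## 8. Rigidity of stationary measures

**Proposition 8.1.** *Let $\nu$ be an ergodic stationary measure that gives no mass to any periodic orbit. Suppose that $\mathfrak d(\nu)\ge0$, or that $\nu$ is carried by countably many stacks. Then $\operatorname{Lip}(\nu)\le2C_0$.*

The proof adapts the drift arguments of Ratner [Ra1] and Benoist–Quint [BQ]. Its first step is a closing lemma of the kind used in [LM]. In this section constants may depend on $T$.

*Proof.* Let $(z_n)_{n\in\mathbb Z}$ be the stationary chain, with ergodic shift $\mathsf S$. Let
$$\mathcal T=\bigcap_n\sigma(z_k:k\le-n),$$
and let $\nu_n$ be the law of $z_n$ given $\mathcal T$. The sequence $(\nu_n)$ is stationary, and $\nu_nP=\nu_{n+1}$. Given $\mathcal T$, the process is still Markov with operator $P$. By reverse martingale convergence,
$$\delta_{z_{-n}}P^n\to\nu_0\quad\text{almost surely}.\tag{8.1}$$
We will use Maker's consequence of Birkhoff's theorem: if uniformly bounded functions $\varphi_n$ tend to $0$ almost surely, then
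$$\frac1J\sum_{n\le J}\varphi_n\circ\mathsf S^n\to0\quad\text{almost surely}.\tag{8.2}$$
Let $\mathcal P_J$ be the partition of $Z$ according to the grid cube of side $e^{-JT}$ in $\mathbb R^4$ containing $\mathbf v(z)$. These partitions are nested because $e^T\in\mathbb N$.

**Step 1: positive transverse dimension.** We claim that, with positive probability,
$$\limsup_{J\to\infty}-\tfrac1J\log\nu_0(\mathcal P_J(z_0))>0.\tag{8.3}$$

Suppose not, and fix a large integer $M$. At most $2^n$ cells of $\mathcal P_{Mn}$ have $\nu_n$-mass at least $2^{-n}$. By (8.2), almost surely $z_n$ lies in one of these cells for a set of $n$ of density one.

Condition on $\mathcal T$ and $z_0$. For $\nu$-almost every $z_0$ there is then a set $\mathcal N$ of density one such that, for $n\in\mathcal N$, some cell of $\mathcal P_{Mn}$ has $\delta_{z_0}P^n$-mass at least $2^{-n-1}$.

By (7.2), the element $\gamma^{(n)}$ determines $R_n$ up to $Ce^{-nT}$, with $C$ independent of $T$. It therefore confines each $r_k$, given the earlier ones, to an interval of length $Ce^{-T}<c_0/2$. By (P2), each value of $\gamma^{(n)}$ has probability at most $10^{-n}$. So at least $5^n/2$ values lead to the same cell.

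Multiply these values on the left by the inverse of one of them, and put $\mathbf v=\mathbf v(z_0)$. We obtain a set $\Delta_n\subset\Gamma_0$ of at least $5^n/2$ elements, of word length $O(n)$, with
$$|\gamma\cdot\mathbf v-\mathbf v|\le e^{(C-M)n}\qquad(\gamma\in\Delta_n).$$
Here and below $C$ is independent of $M$.

Consider the linear system $(\gamma-1)\mathbf w=0$, $\gamma\in\Delta_n$, on $\mathbb R^4$. Its coefficients lie in $K\cap\mathbb R$. Their conjugates, and a common denominator, are bounded by $e^{Cn}$. By Liouville's inequality, every nonzero minor has absolute value at least $e^{-Cn}$.

For large $M$, the approximate solution $\mathbf v$ forces the rank to be at most $3$. If the rank were at most $2$, then $\Delta_n$ would fix a 2-plane pointwise. The pointwise stabilizer of a 2-plane in $G\cong\mathrm{SO}(3,1)^\circ$ is abelian. So $\Delta_n$ would lie in a cyclic subgroup of $\Gamma_0$ and would have only $O(n)$ elements.

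Hence for large $n\in\mathcal N$, the solutions form a line $\mathbf l_n$, spanned by a vector of $3\times3$ minors. By Cramer's rule, $\mathbf l_n$ makes an angle at most $e^{(C-M)n}$ with $\mathbf v$. By Liouville's inequality again, distinct lines $\mathbf l_n,\mathbf l_{n'}$ with $n<n'\le2n$ make an angle at least $e^{-Cn}$.

For large $M$ the lines are therefore eventually constant along $\mathcal N$, and equal to $\mathbb R\mathbf v$. Thus $z_0$ lies over a special orbit. This contradicts Lemma 7.3 and the hypothesis on $\nu$, proving (8.3).

**Step 2: coupling nearby states.** Let $z=(x,\omega)$ and $z'=(x',\omega')$ satisfy $g(x')=g(x)h$, where $d(h,1)\le J^{-2}$ and $J$ is large. Put
$$\rho=\max_{|R|\le3}|\operatorname{Im}h(R)|.$$
On $[-3,3]$, the function $\operatorname{Im}h$ is a real polynomial of degree at most $2$ divided by a polynomial close to $1$. The coefficients of the numerator vanish on $H$ and are local coordinates transverse to $H$. Consequently:

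* $\rho\asymp|\mathbf v(z)-\mathbf v(z')|$;
* $\operatorname{Im}h$ is $C\rho$-Lipschitz on $[-3,3]$;
* $|\operatorname{Im}h|\ge c\rho$ on $[-3,3]$ outside two intervals of length $c_0/4$.

Couple the chains from $z$ and $z'$ as follows. Write $x'_k=x_kh_k$, starting with $h_0=h$. At step $k$, try to make the same stack operation with $r_k=\operatorname{Re}h_k(r'_k)$. After a failure, continue independently.

After $k\ge1$ successful steps, induction gives
$$R_k=\operatorname{Re}h(R'_k),\qquad h_k(\zeta)=e^{kT}\big(h(R'_k+e^{-kT}\zeta)-R_k\big).$$
Thus
$$d(h_k,n_{iv_k})\le CJ^{-2},\qquad\text{where } v_k=e^{kT}\operatorname{Im}h(R'_k).\tag{8.4}$$
In particular, $\operatorname{Re}h_k$ is $CJ^{-2}$-close to the identity in $C^1$. By (P1), as long as the top letters of the stacks agree, step $k$ can be made to fail with probability at most
$$C\big(e^{kT}\rho+J^{-2}\big).\tag{8.5}$$

**Step 3: pairs at many scales.** By (8.3) there is $\chi>0$ such that, with positive probability, the set
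$$E_0=\{z:\nu_0(\mathcal P_J(z))\le e^{-\chi J}\text{ for infinitely many }J\}$$
has positive $\nu_0$-measure. Fix a realization of $(\nu_n)$ with this property that is typical for the countably many almost sure statements below.

Fix an integer $m$ with $m\chi/4>\log162$. Let $p\in\mathbb N$, let $\eta>0$ be rational, and choose $\ell\geq1$ with $e^{-\ell T}\le\eta$. The constants below do not depend on $p$, $\eta$ or $J$. Using the Prokhorov metric, put
$$e_n(z)=\mathbb P_z\big(\operatorname{dist}(\delta_{z_\ell}P^{n-\ell},\nu_n)>\eta\big).$$
By (8.1) and (8.2), the Cesàro means of $e_n(z)$ tend to $0$ for $\nu_0$-almost every $z$.

Put $\varepsilon'=\chi/(10\log\#\mathcal A)$. If $\mathfrak d(\nu)\ge0$, call a trajectory *deep* if the sum of its increments falls below $-\varepsilon'J$ during the first $J$ steps. By Birkhoff's theorem, the probability of this event tends to $0$ as $J\to\infty$, from $\nu_0$-almost every state.

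By Egorov's theorem, choose $E\subset E_0$ of positive measure on which these convergences are uniform. If instead $\nu$ is carried by countably many stacks, take the stack to be constant on $E$, and call no trajectory deep.

By the Borel–Cantelli lemma, for infinitely many $J$ the set
$$E_J=\{z\in E:\nu_0(\mathcal P_J(z))\le e^{-\chi J}\}$$
has measure at least $J^{-2}$. Let $\mathsf H$ denote entropy for the normalized restriction of $\nu_0$ to $E_J$. Then $\mathsf H(\mathcal P_J)\ge\chi J-2\log J$.

Let $\mathcal Q_J$ be a partition recording $g(x)$ to within $J^{-2}$ and the first $\lceil2\varepsilon'J\rceil$ letters of the stack. We can arrange $\log\#\mathcal Q_J\le\chi J/5+O(\log J)$. For large $J$, the chain rule gives
$$\frac1J\sum_{0\le s<J}\mathsf H(\mathcal P_{s+m}\mid\mathcal P_s\vee\mathcal Q_J)\ge\frac{m\chi}2.$$

Consider a probability distribution on the $e^{4mT}$ subcubes of a cube. Suppose two independent samples fall in non-touching subcubes with probability $t$. Then some subcube and its neighbours, at most $81$ cubes in all, carry mass at least $1-t$. So the entropy is at most $\log162+4mTt$.

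Now choose $s<J$ uniformly, and choose $z,z'\in E_J$ conditionally independently given $\mathcal P_s\vee\mathcal Q_J$. By the preceding bound, their $\mathcal P_{s+m}$-cubes do not touch with probability at least $\chi/(16T)$. Put $n=s-p$. With probability $1-o(1)$, we also have $n>\ell$ and $e_n(z),e_n(z')\le1/10$.

Let $c_4=\chi/(32T)$. For at least $c_4J$ values of $n\le J$, we have found $z,z'\in E$ in the same $\mathcal Q_J$-cell such that
$$ce^{-pT}\le e^{nT}\rho\le Ce^{-pT},\qquad e_n(z),\,e_n(z')\le\tfrac1{10}.\tag{8.6}$$

**Step 4: the drift.** Couple the chains from such a pair as in Step 2. There is an outcome of the first $\ell$ steps with all the following properties.

* The coupling has succeeded so far. This fails with probability $o(1)$.
* We have $|\operatorname{Im}h(R'_\ell)|\ge c\rho$. Since $|R'_\ell-r'_0|\le2e^{-T}$, this fails with probability at most $1/5$, by (P2).
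* Both $\delta_{z_\ell}P^{n-\ell}$ and $\delta_{z'_\ell}P^{n-\ell}$ are $\eta$-close to $\nu_n$. This fails with probability at most $1/5$.
* The conditional probability that the trajectory from $z$ is deep is at most $\eta$. This fails with probability $o(1)$.

Fix such an outcome, and put $v=e^{nT}\operatorname{Im}h(R'_\ell)$. Then $ce^{-pT}\le|v|\le Ce^{-pT}$.

Sum (8.5) over $\ell\le k<n$. Outside an event of probability at most $C'|v|+2\eta$, the coupling succeeds up to time $n$ and the two stacks agree on a long initial segment. In that case $v_n=v+O(e^{-\ell T})$. By (8.4), the state $z'_n$ is then within $C\eta$ of $z_nn_{iv}$.

It follows that $\nu_n$ belongs to the set $\mathcal M_{p,\eta}$ of probability measures $\mu$ on $Z$ with the following property: for some $v$ with $ce^{-pT}\le|v|\le Ce^{-pT}$, there is a coupling of $\mu$ and $\mu n_{iv}$ in which the distance exceeds $C\eta$ with probability at most $C'|v|+C\eta$.

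This holds for a set of $n$ of upper density at least $c_4$. So Birkhoff's theorem gives $\mathbb P(\nu_0\in\mathcal M_{p,\eta})\ge c_4$. Let $\eta\to0$. By compactness, with probability at least $c_4$,
$$\|\nu_0n_{iv}-\nu_0\|\le C'|v|\qquad\text{for some }v\text{ with }0<|v|\le Ce^{-pT}.$$

With probability at least $c_4$, this holds for infinitely many $p$. The inequality passes to integer multiples of $v$ and to limits. Hence $\operatorname{Lip}(\nu_0)\le C'$ with positive probability.

On that event, (7.3) gives $\operatorname{Lip}(\nu_n)\le2C_0$ for all large $n$. By ergodicity, $\operatorname{Lip}(\nu_0)\le2C_0$ almost surely. Since $\nu=\mathbb E\nu_0$, the proposition follows. ∎

**Corollary 8.2.** *Every stationary measure $\nu$ that gives no mass to any periodic orbit has $\mathfrak d(\nu)<0$.*

*Proof.* Almost every ergodic component also gives no mass to periodic orbits. If such a component had $\mathfrak d\ge0$, then Proposition 8.1 and Lemma 7.1 would give $\mathfrak d<0$. ∎

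## 9. Proofs of the main results

*Proof of Theorem A.* Let $F\subset X$ be closed and $AU$-invariant, and suppose it does not lie over finitely many periodic orbits. We show that $F=X$.

Choose a sequence $y_i\in F$, possibly constant, such that each periodic orbit lies under only finitely many terms. Choose $q_i\in Q$ with $q_iy_i\in\mathcal K$. Write $q_i=b_1\cdots b_k$ with $b_j\in\mathcal A\setminus\{*\}$, and start the chain at
$$(q_iy_i,\ b_1\cdots b_k*\!*\!*\cdots).$$

Each step multiplies the point $(\omega_1\omega_2\cdots)^{-1}x$ on the right by $n_ra_T$. This point starts at $y_i$, so it stays in $F$. The letter $*$ is never pushed. Thus whenever the chain is in the clopen set $Z_*=\{\omega_1=*\}$, it is in $F\times\{*^\infty\}$.

Let $\nu^{(i)}$ be a limit measure from this state, and let $\nu$ be a limit point of the measures $\nu^{(i)}$. Then $\nu$ is stationary, and
$$\operatorname{supp}\nu\cap Z_*\subset F\times\{*^\infty\}.\tag{9.1}$$
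By Lemma 7.2, $\nu$ gives no mass to periodic orbits. So $\mathfrak d(\nu)<0$ by Corollary 8.2.

The number of stack letters other than $*$ is nonnegative. It changes by the increment, except that popping $*$ leaves it unchanged. Hence $\mathfrak d(\nu^{(i)})+\nu^{(i)}(Z_*)\ge0$. In the limit,
$$\nu(Z_*)\ge-\mathfrak d(\nu)>0.$$

Choose an ergodic component $\nu'$ that satisfies (9.1), gives no mass to periodic orbits, and has $\nu'(Z_*)>0$. It is carried by the absorbing set of states whose stack is eventually $*$. There are countably many such stacks, so Proposition 8.1 gives $\operatorname{Lip}(\nu')\le2C_0$.

Fix $v>0$ with $2C_0v<\nu'(Z_*)$. For each $k$, we can couple $k+1$ samples of $\nu'$ so that, outside an event of probability at most $2C_0v$, each is the translate of the previous one by $n_{iv/k}$. By (9.1), some $y\in\mathcal K$ therefore satisfies $yn_{ijv/k}\in F$ for $j=0,\dots,k$. Let $k\to\infty$ and use $U$-invariance. We obtain $y=\Gamma g$ with
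$$yn_z\in F\qquad\text{whenever }0\le\operatorname{Im}z\le v .$$

Loxodromic fixed points of $\Gamma$ are dense in $\widehat{\mathbb C}$. Choose $z$ in the interior of this strip such that $g(z)$ is one of them. Along a sequence $t\to\infty$, the frames $yn_za_t$ converge to a frame $y'$ tangent to a closed geodesic. For every $w\in\mathbb C$ and all large $t$,
$$yn_za_tn_w=yn_{z+e^{-t}w}\,a_t\in F .$$
Hence $y'N\subset F$, and (F5) gives $F=X$. ∎

*Proof of Corollary B.* An $H$-orbit over a periodic orbit $Y$ is a connected component of the preimage of $Y$, so it is closed. Apply Theorem A to the closure of any other $H$-orbit, or to the closure of the given union. ∎

*Proof of Corollary C.* Fix a relatively compact nonempty open set $O\subset X$. The components of the preimage of a periodic orbit $Y$ form a locally finite family. They are indexed by the cosets of the image in $Q$ of the corresponding surface group. If this image has infinite index, some component misses $O$.

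If this happened for infinitely many $Y$, the closure of the union of these components would be a proper closed $H$-invariant set contradicting Theorem A. ∎
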